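\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}

\DeclareMathOperator{\Strat}{Strat}
\DeclareMathOperator{\Repf}{Repf}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\fg}{\mathfrak{g}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\alph*)}}

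\title{Stratified bundles and bounded wild ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the ramification of a stratified bundle in characteristic $p>0$ by a condition on the poles of its differential operators. For finite monodromy we show that this condition recovers the whole logarithmic ramification filtration of Abbes and Saito; the lowest step is Kindler's theorem on regular singularities and tame coverings. We then drop the assumption of finite monodromy. If $X$ and its compactification are defined over $\Fb$ and the fundamental group $\pi_1(X,R)$ with modulus $R$ is finite, then every stratified bundle with ramification bounded by $R$ comes from a representation of $\pi_1(X,R)$. This gives Gieseker's conjecture with an arbitrary modulus for such varieties. We also extend the theorem of Esnault and Srinivas, on varieties with boundary of codimension at least two, from $\Fb$ to every algebraically closed field of characteristic $p$.
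\end{abstract}
\maketitle

\section{Introduction}

On a smooth complex variety, the fundamental group governs the regular singular flat connections. In particular, by the theorem of Malcev and Grothendieck \cite{Gro}, they are all trivial if the \'etale fundamental group is trivial. An irregular connection is never trivialized by a finite \'etale covering. Over an algebraically closed field $k$ of characteristic $p>0$, flat connections are replaced by \emph{stratified bundles}, i.e.~$\cO_X$-coherent $\mathscr{D}_{X/k}$-modules, and wild coverings do produce irregular objects. Kindler proved that a stratified bundle is regular singular with finite monodromy precisely when a tame covering trivializes it \cite[Thm.~1.1]{Kin}. The purpose of this article is to extend this theorem to all bounds on the wild ramification, and then to bundles whose monodromy is not assumed to be finite.

Let $X$ be a smooth, connected $k$-variety of dimension $d$, and $v$ a geometric valuation of $k(X)$. Choose coordinates $x_1,\ldots,x_d$ at the generic point of the corresponding divisor, with $x_1$ a uniformizer. For $\rho\in\Q_{\geq0}$, we call a stratified bundle \emph{$\rho$-bounded at $v$} if its generic fiber contains an $\cO_v$-lattice which is stable under the operators
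\[x_1^{m_1+\lceil\rho|m|\rceil}\,\partial^{(m)},\qquad m\in\N^d.\]
For $\rho=0$ these are the logarithmic differential operators, and the condition is regular singularity along $v$. Our first result is the following.

\begin{Theorem}\label{thm:finite}
Let $\mathcal{V}$ be any set of geometric valuations of $k(X)$, and $\rho:\mathcal{V}\to\Q_{\geq0}$ any function. For a stratified bundle $E$ on $X$ the following are equivalent:
\begin{enumerate}
\item $E$ has finite monodromy and is $\rho(v)$-bounded at every $v\in\mathcal{V}$.
\item $E$ is trivialized by a finite Galois \'etale covering whose logarithmic ramification at every $v\in\mathcal{V}$ is bounded by $\rho(v)+$ in the sense of Abbes and Saito.
\end{enumerate}
\end{Theorem}

Kindler's theorem is the case where $\rho=0$ and $\mathcal{V}$ consists of the boundary components of all good partial compactifications.

Now let $X\subset\Xb$ be a dense open immersion into a normal, proper variety. Let $D_1,\ldots,D_s$ be the prime divisors of $\Xb$ contained in $\Xb\setminus X$. A \emph{modulus} is a divisor $R=\sum\rho_iD_i$ with $\rho_i\in\Q_{\geq0}$. We write $\Strat(X,R)$ for the Tannakian category of stratified bundles which are $\rho_i$-bounded along every $D_i$. We write $\pi_1(X,R)$ for the quotient of the \'etale fundamental group which classifies the coverings with logarithmic ramification bounded by $\rho_i+$ along every $D_i$. A base point in $X(k)$ is understood.

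\begin{Corollary}\label{cor:reps}
The fiber functor at the base point identifies the objects of $\Strat(X,R)$ having finite monodromy with the category $\Repf_k^{\mathrm{cont}}\pi_1(X,R)$ of finite dimensional continuous representations.
\end{Corollary}

In general $\Strat(X,R)$ also contains objects with infinite monodromy (Remark \ref{rem:example}). Our main result says that $\pi_1(X,R)$ detects these as well.

\begin{Theorem}\label{thm:main}
Let $R$ be any modulus, and assume one of the following:
\begin{enumerate}[label=\textup{(\roman*)}]
\item the pair $X\subset\Xb$ is defined over the subfield $\Fb\subset k$;
\item $\Xb\setminus X$ has codimension at least $2$ in $\Xb$.
\end{enumerate}
Then:
\begin{enumerate}
\item If $\Strat(X,R)$ contains a nontrivial object of rank $r$, then $\pi_1(X,R)$ has a nontrivial continuous $k$-representation of dimension $r$.
\item If $\pi_1(X,R)$ is finite, then every object of $\Strat(X,R)$ has finite monodromy, so that $\Strat(X,R)\cong\Repf_k\pi_1(X,R)$.
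\end{enumerate}
In particular, all objects of $\Strat(X,R)$ are trivial if and only if $\pi_1(X,R)=1$.
\end{Theorem}

A stratified bundle lies in $\Strat(X,R)$ for some $R$ exactly when its Taylor series has a positive radius of convergence at each $D_i$ (Remark \ref{rem:convergent}). In case (ii) there are no $D_i$. Hence:

\begin{Corollary}\label{cor:sc}
Suppose that $X$ is simply connected. In case \textup{(i)}, a stratified bundle on $X$ is trivial if and only if its Taylor series has a positive radius of convergence at each $D_i$. In case \textup{(ii)}, every stratified bundle on $X$ is trivial.
\end{Corollary}

Let us compare this with earlier work. Gieseker \cite{Gie} conjectured that a simply connected, smooth, projective variety carries only trivial stratified bundles. Esnault and Mehta proved this \cite{EM}, and Langer and Zhang extended it to normal, proper varieties \cite{LZ}. For open varieties, Kindler studied special cases of the regular singular version \cite{Kin2}. Esnault and Srinivas proved case (ii) of Corollary \ref{cor:sc} for $k=\Fb$ and $\Xb$ projective \cite[Thm.~3.2]{ES}. Case (i) of Theorem \ref{thm:main} allows a divisorial boundary with an arbitrary bound on the wild ramification, and case (ii) removes their restriction on the ground field. Resolution of singularities is not used.

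We have not been able to decide whether Theorem \ref{thm:main} holds without assuming (i) or (ii). The main obstacle is that a wild covering of a special fiber need not lift. We also make no claim about stratified bundles which are not bounded by any modulus.

The article is arranged as follows. Section \ref{sec:taylor} translates boundedness into a growth condition on Taylor series, and Section \ref{sec:finite} deduces Theorem \ref{thm:finite} from the description of ramification by dilatations in \cite{AS,Sai}. Radii of convergence play a similar role for $p$-adic differential modules in \cite{Ked,Xia}. In Section \ref{sec:presentations} we present a bounded stratified bundle by an infinite sequence of matrices of bounded degree. In Section \ref{sec:states} we show that the exact bound $R$ can be certified by finite dimensional data attached to each term, subject to conditions on consecutive terms only. This rests on the fact that Cartier operators contract degrees, an idea taken from \cite{Chr,And}. The bundle thus becomes an infinite path in a constructible graph. In Section \ref{sec:closing} we produce a closed path by means of Hrushovski's theorem, whose use in this subject is due to \cite{EM}. Section \ref{sec:small} treats case (ii).

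\medskip
\noindent\emph{Notation:} Varieties are separated and of positive dimension, $K=k(X)$, and $F$ is the absolute Frobenius. For a matrix $A$, we write $A^F$ for the matrix of $p$-th powers of its entries. The valuation of a vector or matrix is the minimum over its entries. A valuation is \emph{geometric} if it is the normalized valuation of a prime divisor on a normal model of $K$. We use Katz's theorem \cite[Thm.~1.3]{Gie}: stratified bundles $E$ on $X$ are equivalent to sequences $(E_n)_{n\geq0}$ of coherent sheaves with isomorphisms $F^*E_{n+1}\cong E_n$. Here $E_0=E$, all $E_n$ are locally free, and $E_n\subset E$ is the subsheaf killed by the differential operators of order $<p^n$ which kill $1$. A function $f$ acts on $E_n$ as $f^{p^n}$.

\section{Taylor Series and Bounded Ramification}\label{sec:taylor}

A separating transcendence basis $x=(x_1,\ldots,x_d)$ of $K/k$ defines divided power operators $\partial^{(m)}$, $m\in\N^d$, and a ring homomorphism
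\[\tau:K\to K[[\xi_1,\ldots,\xi_d]],\qquad \tau(f)=\sum_m\partial^{(m)}(f)\xi^m.\]
Let $E$ be a stratified bundle and $e=(e_1,\ldots,e_r)$ a basis of its generic fiber $E_K$. The \emph{Taylor matrix} $T=\sum_mT_m\xi^m$ is defined by $\sum_m\partial^{(m)}(e)\xi^m=eT$. A change of basis $g$ replaces $T$ by $g^{-1}T\tau(g)$. The Taylor series for $x$ are obtained from those for another system $x'$ by the substitution $\xi_i'=\tau(x_i')-x_i'$.

We call $x$ \emph{adapted} to a geometric valuation $v$ if $x_1$ is a uniformizer and $x_2,\ldots,x_d\in\cO_v$ lift a separating transcendence basis of the residue field. Then the $\partial^{(m)}$ preserve $\cO_v$, and the Leibniz rule gives
\begin{equation}\label{eq:adapted}
v(\partial^{(m)}f)\geq v(f)-m_1\qquad(f\in K).
\end{equation}

In order to pass to wild coverings later, we also allow coordinates which are not adapted.

\begin{Definition}
Let $v$ be a geometric valuation, $x$ a separating transcendence basis, and $a\in\Q_{\geq0}^d$. Put
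\[w\Big(\sum_mf_m\xi^m\Big)=\inf_m\,\big(v(f_m)+a\cdot m\big),\]
and call a series $f$ \emph{bounded} if $w(f)>-\infty$. The triple $(v,x,a)$ is a \emph{gauge} if $\tau(f)$ is bounded for all $f\in K$. A stratified bundle is \emph{bounded} for a gauge if its Taylor matrix is bounded. This does not depend on the basis.
\end{Definition}

\begin{Lemma}\label{lem:gauge}
Let $(v,x,a)$ be a gauge and $t$ a uniformizer of $v$.
\begin{enumerate}
\item $w(\tau(f))=v(f)$ for all $f\in K$.
\item $E$ is bounded if and only if $E_K$ contains an $\cO_v$-lattice stable under all $t^{\lceil a\cdot m\rceil}\partial^{(m)}$.
\item The bounded stratified bundles form a Tannakian subcategory, closed under subquotients.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) After a finite extension of valued fields and a rescaling of the variables, $w$ becomes the Gauss valuation on $\cO[[\eta]][1/t]$ for a discrete valuation ring $\cO$. So $w$ is multiplicative on bounded series, and $w(\tau f)+w(\tau f^{-1})=0$ for $f\neq0$. Looking at constant terms, the two summands are at most $v(f)$ and $-v(f)$. The claim follows.

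(b) In a basis of such a lattice, $w(T)\geq-1$. Conversely, let $T$ be bounded. For $e\in E_K$ with coordinate vector $u$, put $\nu(e)=w(T\tau(u))$. Then $v(u)+w(T)\leq\nu(e)\leq v(u)$ and $\nu(fe)=v(f)+\nu(e)$. As $\partial^{(l)}\partial^{(m)}$ is an integer multiple of $\partial^{(l+m)}$, we have
\begin{equation}\label{eq:nu}
\nu(\partial^{(m)}e)\geq\nu(e)-a\cdot m.
\end{equation}
Thus $\{\nu\geq0\}$ is a lattice as required.

(c) Sums, subquotients and tensor products are clear from the matrices. For duals it suffices to bound $\det(T)^{-1}$, so we may assume that $E$ has rank one. Then \eqref{eq:nu} says $w(T)\geq0$, and $T^{-1}=\sum_j(1-T)^j$ is bounded.
\end{proof}

\begin{Proposition}\label{prop:log}
Let $x$ be adapted to $v$, and $a=(\rho+1,\rho,\ldots,\rho)$ with $\rho\in\Q_{\geq0}$. Then $(v,x,a)$ is a gauge, and $E$ is bounded for it if and only if $E$ is $\rho$-bounded at $v$. This condition is independent of the adapted system $x$.
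\end{Proposition}

\begin{proof}
By \eqref{eq:adapted} we have $w(\tau(f)-f)\geq v(f)+\rho$. So we have a gauge, and Lemma \ref{lem:gauge}(b) applies. If $x'$ is also adapted, the same inequality gives $w(\tau(x_i')-x_i')\geq a_i$. Hence the change of coordinates takes bounded series to bounded series.
\end{proof}

\begin{Remark}\label{rem:convergent}
Call $\sum f_m\xi^m$ \emph{convergent at $v$} if $v(f_m)\geq-C(|m|+1)$ for some $C$, i.e.~if its radius of convergence is positive. In adapted coordinates every $\tau(f)$ is convergent by \eqref{eq:adapted}. Convergent series are stable under substitution, and a convergent substitution with invertible linear part has a convergent inverse. Hence $\tau(f)$ is convergent in all coordinates, and the convergence of a Taylor matrix depends neither on the coordinates nor on the basis. When it holds, we say that $E$ is \emph{convergent at $v$}. This is equivalent to being $\rho$-bounded at $v$ for some $\rho$, so it passes to $E^\vee$. It holds if $E$ is bounded for some gauge $(v,x,a)$, and it always holds if $v$ is a prime divisor of $X$.
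\end{Remark}

\begin{Remark}\label{rem:example}
Let $f_0,f_1,\ldots\in xk[x]$ be any polynomials of degree $\leq\rho$. There is an extension of $\cO$ by $\cO$ on $\mathbb{A}^1_k$ whose Taylor matrix has the off-diagonal entry $\sum_n(\tau(f_n)-f_n)^{p^n}$. It is $\rho$-bounded at infinity. Its monodromy is infinite whenever the solution $\sum_nf_n^{p^n}\in k[[x]]$ is transcendental over $k(x)$.
\end{Remark}

\section{Bounded Stratified Bundles with Finite Monodromy}\label{sec:finite}

We first recall the description of the logarithmic ramification filtration that we need. Let $L/K$ be a finite Galois extension, $x$ a system adapted to $v$, and $s>0$ a rational number. Let $K'$ be a finite extension of the completion $K_v$ which splits $L$ and contains an element $\varpi$ of valuation $s$. The substitution
\[\xi_1=x_1\varpi\eta_1,\qquad\xi_i=\varpi\eta_i\quad(i>1)\]
turns $\tau$ into a homomorphism from $K$ to the Tate algebra $K'\langle\eta\rangle$.

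\begin{Theorem}[{\cite{AS}, \cite[\S\S1.1--1.3]{Sai}}]\label{thm:AS}
The logarithmic ramification of $L/K$ at $v$ is bounded by $s$ if and only if, for $K'$ large enough, $L\otimes_{K,\tau}K'\langle\eta\rangle$ is a product of copies of $K'\langle\eta\rangle$.
\end{Theorem}

In the language of \cite{Sai}, $\cO_{K'}\langle\eta\rangle$ is the completed dilatation of the logarithmic product, and the condition is that its normalization in $L$ is a split covering over the closed fiber. Hensel's lemma gives the form above. By definition, ``bounded by $\rho+$'' means bounded by every rational $s>\rho$. For $\rho=0$ this is tameness.

The operators $\partial^{(m)}$, and hence $\tau$, extend uniquely to $L$.

\begin{Lemma}\label{lem:fields}
Let $a=(\rho+1,\rho,\ldots,\rho)$. The logarithmic ramification of $L/K$ at $v$ is bounded by $\rho+$ if and only if, for every extension $v'$ of $v$ to $L$ and every $f\in L$, the series $\tau(f)$ is bounded with respect to $v'$ and $a$.
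\end{Lemma}

\begin{proof}
The $K'\langle\eta\rangle$-algebra maps $L\otimes_{K,\tau}K'\langle\eta\rangle\to K'[[\eta]]$ are given by $\iota\circ\tau$, where $\iota$ runs through the $K$-embeddings $L\to K'$. So the algebra splits if and only if all series $\iota\tau(f)$ lie in $K'\langle\eta\rangle$. If the $\tau(f)$ are bounded, this holds for every $s>\rho$.

Conversely, suppose that it holds for every $s>\rho$. It suffices to consider $f$ integral over $\cO_v$. Then $\iota\tau(f)\in K'\langle\eta\rangle$ is integral over $\cO_{K'}\langle\eta\rangle$, so its Gauss valuation is nonnegative. This means
\[v'(\partial^{(m)}f)+m_1+s|m|\geq0\]
for all $m$, where $v'$ is induced by $\iota$. Let $s$ tend to $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite} and Corollary \ref{cor:reps}]
By \cite[Prop.~2.15, Cor.~2.19]{Kin}, a stratified bundle has finite monodromy if and only if a connected Galois \'etale covering $Y\to X$ trivializes it. The bundles trivialized by $Y$ correspond to the representations of its Galois group, by taking horizontal sections on $Y$.

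Let $Y$ trivialize $E$, and put $L=k(Y)$. Write a basis $e$ of $E_K$ as $e=h\Phi$, where $h$ is a horizontal basis over $Y$ and $\Phi\in\mathrm{GL}_r(L)$. Then
\begin{equation}\label{eq:fundamental}
\tau(\Phi)=\Phi T.
\end{equation}
If $Y$ is as in (b), then $\tau(\Phi)$ is bounded by Lemma \ref{lem:fields}. So $T$ is bounded, and (a) follows from Proposition \ref{prop:log}.

Assume (a), and choose $Y$ so that its Galois group acts faithfully on the $k$-span of $h$. Then the entries of $\Phi$ generate the $K$-algebra $L$. By \eqref{eq:fundamental}, their Taylor series are bounded at every extension of every $v\in\mathcal{V}$. The same therefore holds for all elements of $L$, and Lemma \ref{lem:fields} gives (b). The corollary is now immediate.
\end{proof}

\section{Presentations of Bounded Degree}\label{sec:presentations}

From now on $X\subset\Xb$ is a normal compactification. Let $\Sigma_\infty$ be the set of prime divisors of $\Xb$ contained in $\Xb\setminus X$. Fix a family $\fg$ of gauges $(v,x_v,a_v)$, one for each $v\in\Sigma_\infty$. We call $E$ \emph{$\fg$-bounded} if it is bounded for each of them. Let $k_0\subset k$ be an algebraically closed subfield over which $X\subset\Xb$ and $\fg$ are defined.

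For $v\in\Sigma_\infty$ choose a system $y_v$ adapted to $v$ and defined over $k_0$. Choose a dense affine open $U=\Spec B\subset X$, defined over $k_0$, which admits \'etale coordinates, and on which all the $x_v$ and $y_v$ are \'etale coordinates. Let $\Sigma_0$ be the set of prime divisors of $X$ not meeting $U$. For $f\in B$ put
\[\deg f=\max\big(\{0\}\cup\{-v(f):v\in\Sigma_0\cup\Sigma_\infty\}\big)\in\N.\]
Then $\deg fg\leq\deg f+\deg g$ and $\deg f^p=p\deg f$. Since $\Xb$ is normal and proper, $B_c=\{f:\deg f\leq c\}$ is finite dimensional, and $B_0=k$. The degree of a matrix is the maximum over its entries.

\begin{Definition}
Fix integers $N\geq r$.
\begin{enumerate}
\item A \emph{presentation} $\bP=(P,\Lambda)$ consists of an idempotent $P\in M_N(B)$ of rank $r$ and $\cO_v$-lattices $\Lambda_v\subset PK^N$ for $v\in\Sigma_0$. It defines the reflexive sheaf on $X$ of those sections of $P\cO_U^N$ which lie in the $\Lambda_v$. The Frobenius pullback of this sheaf has the presentation $\bP^F=(P^F,(\cO_v\Lambda_v^F)_v)$.
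\item An \emph{isomorphism} $A:\bP_1\to\bP_2$ is a pair $A,A'\in M_N(B)$ with
\[A'A=P_1,\quad AA'=P_2,\quad AA'A=A,\quad A'AA'=A',\quad A\Lambda_{1,v}=\Lambda_{2,v}.\]
It amounts to an isomorphism of the two sheaves together with its inverse. Its degree is $\max(\deg A,\deg A')$.
\item A \emph{chain} is a sequence of presentations $\bP_n$, $n\geq0$, with isomorphisms $A_n:\bP_{n+1}^F\to\bP_n$, called \emph{links}. By Katz's theorem, a chain defines a stratified bundle of rank $r$ on $X$.
\item Let $V\subset K$ be a finite dimensional $k$-subspace which contains $1$ and is defined over $k_0$. A presentation has \emph{degree $\leq c$} if $\deg P\leq c$ and each $\Lambda_v$ has a basis in $V^N$. A chain has degree $\leq c$ if all its presentations and links do.
\end{enumerate}
\end{Definition}

\begin{Proposition}\label{prop:bounded}
Let $E$ be convergent at every $v\in\Sigma_\infty$. Then there are $N$, $V$ and $c_1\geq1$ such that $E$ is defined by a chain of degree $\leq c_1$.
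\end{Proposition}

\begin{proof}
Write $M=E(U)$, $M_n=E_n(U)\subset M$ and $M_n^*=(E^\vee)_n(U)\subset M^\vee$. Choose finitely many $e_l\in M$ and $e_l^*\in M^\vee$ with $\sum_le_l\otimes e_l^*=\mathrm{id}$. Put $\deg e=\max_l\deg\langle e_l^*,e\rangle$ and $\deg e^*=\max_l\deg\langle e^*,e_l\rangle$, so that $\deg\langle e^*,e\rangle\leq\deg e^*+\deg e$.

Let $x$ be \'etale coordinates on $U$, and $Q_n=\{0,\ldots,p^n-1\}^d$. Then $M=\bigoplus_{i\in Q_n}x^iM_n$. The components of $e=\sum_ix^i\pi_{n,i}(e)$ are given by
\[\pi_{n,i}=\sum_{m\in Q_n}(-x)^m\partial^{(m)}\partial^{(i)},\]
as one checks on $x^jM_n$ by the binomial theorem; compare the projector in \cite[Thm.~5.1]{Kat1}. By Remark \ref{rem:convergent}, $E$ and $E^\vee$ are convergent at all $v\in\Sigma_0\cup\Sigma_\infty$. So for fixed $e$ we have $\deg\partial^{(m)}e=O(|m|+1)$, and therefore
\begin{equation}\label{eq:growth}
\deg\pi_{n,i}(e)=O(p^n),\quad\text{uniformly in }i\in Q_n.
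\end{equation}
The same holds in $M^\vee$. The identity of $M$ is horizontal, so it equals its own $0$-th component:
\[\mathrm{id}=\sum_l\ \sum_{i+i'\equiv0\bmod p^n}x^{i+i'}\pi_{n,i}(e_l)\otimes\pi_{n,i'}(e_l^*).\]
Here $x^{i+i'}$ is a $p^n$-th power of degree $O(p^n)$. Hence there is an integer $C$, independent of $n$, such that $\mathrm{id}$ lies in the image of $S_n\otimes_kS_n^*$, where $S_n\subset M_n$ and $S_n^*\subset M_n^*$ are the subspaces of elements of degree $\leq Cp^n$.

The pairing of $M_n^*$ with $M_n$ takes values in $B^{p^n}$. Write $[e^*,e]_n=\langle e^*,e\rangle^{1/p^n}$. Since $S_n^*$ generates $M^\vee$, it contains $r$ elements which are independent over $K$. Pairing with them embeds $S_n$ semilinearly into $B_{2C}^r$. So $\dim S_n\leq N:=r\dim B_{2C}$, and we can write
\[\mathrm{id}=\sum_{j=1}^Ns_{n,j}\otimes s_{n,j}^*,\qquad s_{n,j}\in S_n,\quad s_{n,j}^*\in S_n^*.\]
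Define
\[P_n=\big([s_{n,i}^*,s_{n,j}]_n\big),\quad A_n=\big([s_{n,i}^*,s_{n+1,j}]_n\big),\quad A_n'=\big([s_{n+1,i}^*,s_{n,j}]_n\big).\]
These matrices have degree $\leq c_1:=(p+1)C$. The map $e\mapsto([s_{n,j}^*,e]_n)_j$ identifies $M_n$ with the image of the idempotent $P_n$, and $A_n,A_n'$ describe the isomorphism $F^*M_{n+1}\cong M_n$ and its inverse.

For $v\in\Sigma_0$, let $\Lambda_{n,v}$ be the stalk of $E_n$. Choose a system $y$ adapted to $v$, and an affine open $U'\subset U$ on which $y$ are \'etale coordinates and $y_1$ is a unit, both over $k_0$. The stalk $E_v$ has a basis of sections over $U'$, because denominators can be cleared by units of $\cO_v$ of the form $gy_1^{-v(g)}$ with $g\in B$. The components of this basis in the decomposition $E_v=\bigoplus_{i\in Q_n}y^i\Lambda_{n,v}$ generate $\Lambda_{n,v}$. Now apply \eqref{eq:growth} on $U'$ with the coordinates $y$. The coordinates $[s_{n,j}^*,-]_n$ of these components are regular on $U'$, and their poles along $\Xb\setminus U'$ are bounded independently of $n$. So they lie in a finite dimensional space defined over $k_0$. We take for $V$ the sum of these spaces and $k$.
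\end{proof}

We next show how to read off from a chain whether the bundle is trivial. The \emph{standard presentation} $\mathbf{\Pi}$ consists of $\Pi=\mathrm{diag}(1_r,0)$ and the lattices $\Pi\cO_v^N$. The \emph{standard link} $\mathbf{\Pi}^F\to\mathbf{\Pi}$ is $A=A'=\Pi$.

\begin{Definition}
Consider a chain of degree $\leq c$, and fix $J$ with $p^{J-1}>2c$. An interval of indices is \emph{split} if on it there are isomorphisms $\Theta_n:\mathbf{\Pi}\to\bP_n$ of degree $\leq c$ with $A_n\Theta_{n+1}^F=\Theta_n$. A \emph{window} is an interval $[n,n+J]$.
\end{Definition}

The relation $A_n\Theta_{n+1}^F=\Theta_n$ gives $\Theta_{n+1}^F=A_n'\Theta_n$ and $(\Theta_{n+1}')^F=\Theta_n'A_n$. So the degrees of these isomorphisms satisfy
\begin{equation}\label{eq:contract}
p\deg\Theta_{n+1}\leq\deg A_n+\deg\Theta_n.
\end{equation}

\begin{Lemma}\label{lem:windows}
Let $E$ be defined by a chain of degree $\leq c$.
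\begin{enumerate}
\item If $[n,n+J]$ is split for all $n$ in a finite or infinite interval, then the union of these windows is split.
\item $E$ is trivial if and only if all but finitely many windows are split.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Suppose that $(\Theta_i)$ splits an interval of length $\geq J$ ending at $n$, and that $(\widetilde\Theta_i)$ splits $[n-J+1,n+1]$. On the overlap, the automorphisms $g_i=\widetilde\Theta_i'\Theta_i$ of $\mathbf{\Pi}$ have degree $\leq2c$ and satisfy $g_i=g_{i+1}^F$. Thus $p^{J-1}\deg g_n\leq2c$, and $g_n$ is constant. Write $g_n=g^F$ and put $\Theta_{n+1}=\widetilde\Theta_{n+1}g$. This extends the splitting by one step without changing its earlier terms.

(b) If $E$ is trivial, there are compatible $\Theta_n$ for all $n$. By \eqref{eq:contract}, their degrees decrease strictly as long as they exceed $c$, and afterwards they stay $\leq c$. Conversely, (a) shows that a tail of $(E_n)$ is trivial, hence so is $E$.
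\end{proof}

The non-split windows of a nontrivial bundle may be arbitrarily sparse, as one sees by taking most $f_n$ to be zero in Remark \ref{rem:example}. We therefore put the gaps between them into a normal form.

\begin{Lemma}\label{lem:gaps}
Let $E$ be nontrivial and defined by a chain of degree $\leq c_1$. Put $c=pc_1$. Then $E$ is defined by a chain of degree $\leq c$ with the following property. There are $n_1<n_2<\cdots$ such that each window $[n_i,n_i+J]$ is non-split, while the presentations $\bP_j$ with $n_i+J<j<n_{i+1}$, and the links joining them, are standard.
\end{Lemma}

\begin{proof}
Regard the given chain as a chain of degree $\leq c$, and let the $n_i$ be the starting points of its non-split windows. There are infinitely many by Lemma \ref{lem:windows}(b). Let $n=n_i$ and $n'=n_{i+1}$, with $n'\geq n+J+2$. By Lemma \ref{lem:windows}(a), the interval $[n+1,n']$ has a splitting $(\Theta_j)$. From \eqref{eq:contract} we get $\deg\Theta_{j+1}-c_1\leq(\deg\Theta_j-c_1)/p$, so $\deg\Theta_{n'}\leq c_1$.

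Use $\Theta_j$ to replace $\bP_j$ by $\mathbf{\Pi}$ for $n+J<j<n'$. The inner links become standard. The two outer links become $\Theta_{n+J}$ and $(\Theta_{n'}')^F$, both of degree $\leq c$. None of the windows $[n_l,n_l+J]$ is altered.
\end{proof}

\section{Bounded Ramification as a Condition of Finite Type}\label{sec:states}

In this section $k_0=\Fb$. We fix $N$, $V$ and $c$, and a finite field $\F_q$ over which $\Xb$, $X$, $U$, $V$, the divisors in $\Sigma_0\cup\Sigma_\infty$ and the systems $x_v,y_v$ are defined. The following constructions are made for each gauge $(v,x,a)$ in $\fg$. We drop the index $v$.

The ring $B[[\xi]]$ is free over its subring of $p$-th powers, with basis $b_\alpha=y^i\xi^l$, where $\alpha=(i,l)$ and $i,l\in\{0,\ldots,p-1\}^d$. Define the \emph{Cartier operators} $C_\alpha$ by $f=\sum_\alpha b_\alpha C_\alpha(f)^p$, and put $\omega_\alpha=i_1+a\cdot l\geq0$. Since $y$ is adapted, $v(\sum_iy^if_i^p)=\min_i(i_1+pv(f_i))$. Therefore
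\begin{equation}\label{eq:cartier}
w(f)=\min_\alpha\big(\omega_\alpha+p\,w(C_\alpha f)\big).
\end{equation}

\begin{Lemma}\label{lem:test}
There is a finite dimensional subspace $W\subset M_N(B[[\xi]])$, defined over $\F_q$, which consists of bounded matrices, contains $M_N(k)$, and is stable under
\[\varphi\mapsto\varphi_\alpha:=C_\alpha\big(\tau(A')\varphi A\big)\]
for all $\alpha$ and all $A,A'\in M_N(B_c)$.
\end{Lemma}

\begin{proof}
Embed $\cB=B\otimes_kB$ into $B[[\xi]]$ by $f\otimes g\mapsto f\tau(g)$. The functions $y\otimes1$ and $\xi=1\otimes x-x\otimes1$ are \'etale coordinates on $U\times U$. Hence the $C_\alpha$ preserve $\cB$ and extend to its fraction field. The subspace $\cB_e=B_e\otimes B_e$ consists of the functions with poles of order $\leq e$ along each prime divisor $u$ of $\Xb\times\Xb$ outside $U\times U$. As $\cO_u$ is finite over $\cO_u^p$ and $C_\alpha(g^pf)=gC_\alpha(f)$, there is a constant $c'$ with $C_\alpha(\cB_e)\subset\cB_{\lceil e/p\rceil+c'}$ for all $e$. Take $W=M_N(\cB_e)$, where $e\geq\lceil(e+c)/p\rceil+c'$.
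\end{proof}

Given a chain of degree $\leq c$, each $E_n$ is stratified by $(E_{n+j})_j$. Define $T_n\in M_N(B[[\xi]])$ by requiring that $T_n\tau(u)$ be the Taylor series of the section $P_nu$ of $E_n$, for $u\in B^N$. Then
\begin{equation}\label{eq:taylor}
T_n(0)=P_n,\qquad T_n=A_nT_{n+1}^F\tau(A_n'),\qquad T_{n+1}^F=A_n'T_n\tau(A_n).
\end{equation}
Choosing a basis of $P_0K^N$, one sees that $E$ is bounded if and only if $T_0$ is. For $\varphi\in W$, with $\varphi_\alpha$ formed from the link $A_n$, the second identity gives
\begin{equation}\label{eq:trace}
\tr(\varphi T_n)=\tr\big(\tau(A_n')\varphi A_nT_{n+1}^F\big)=\sum_\alpha b_\alpha\tr(\varphi_\alpha T_{n+1})^p.
\end{equation}

Let $b$ be a common denominator of the weights in $\fg$. Fix an integer $c_2\geq0$ which is at least as large as all the $\omega_\alpha$, and let $I$ be the finite set $[-c_2,0]\cap\frac1b\Z$.

\begin{Definition}
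A \emph{state} consists of a presentation $\bP$ of degree $\leq c$ and, for each gauge in $\fg$, a function $\mu:W\to I$. We require that the sets $\{\mu\geq s\}$, $s\in I$, be linear subspaces, and that
\begin{equation}\label{eq:state}
\mu(\varphi)\leq v\big(\tr(\varphi(0)P)\big)\qquad(\varphi\in W).
\end{equation}
An \emph{edge} from $(\bP,\mu)$ to $(\bP^+,\mu^+)$ is a link $A:(\bP^+)^F\to\bP$ of degree $\leq c$ such that, for each gauge,
\begin{equation}\label{eq:edge}
\mu(\varphi)=\min\Big(0,\ \min_\alpha\big(\omega_\alpha+p\,\mu^+(\varphi_\alpha)\big)\Big)\qquad(\varphi\in W).
\end{equation}
\end{Definition}

\begin{Proposition}\label{prop:states}\leavevmode
\begin{enumerate}
\item The paths of states of a given finite length are parametrized by the $k$-points of a constructible set defined over $\F_q$. The paths containing a non-split window form a constructible subset defined over $\F_q$.
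\item The chain underlying an infinite path defines a $\fg$-bounded bundle.
\item If a chain of degree $\leq c$ defines a $\fg$-bounded bundle, then for $c_2$ large enough it underlies an infinite path.
\end{enumerate}
\end{Proposition}

\begin{proof}
(a) We record each lattice by a basis in $V^N$, and each $\mu$ by the subspaces $\{\mu\geq s\}$. All data then lie in finite dimensional vector spaces and Grassmannians over $\F_q$. On a finite dimensional subspace of $K$ defined over $\F_q$, each of our valuations is described by a finite flag defined over $\F_q$. Two bases of the same $K$-subspace span the same lattice if and only if the minimal valuation of the $r\times r$ minors is the same for either basis and for their union. The graphs of the $C_\alpha$ are algebraic. So all conditions, including the existence of a splitting, are built from polynomial equations over $\F_q$ by logical operations and quantifiers over finite dimensional spaces. Chevalley's theorem applies.

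(b) Define $w_j$ like $w$, using only the monomials $\xi^m$ with all $m_i<p^j$. As in \eqref{eq:cartier}, $w_{j+1}(f)=\min_\alpha(\omega_\alpha+p\,w_j(C_\alpha f))$. We claim that
\[w_j(\tr(\varphi T_n))\geq\mu_n(\varphi)\quad\text{for all }j,\ n\text{ and }\varphi\in W.\]
For $j=0$ this is \eqref{eq:state}. The step from $j$ to $j+1$ follows from \eqref{eq:trace} and \eqref{eq:edge}. Taking the elementary matrices for $\varphi$, we obtain $w(T_0)\geq-c_2$.

(c) By \eqref{eq:taylor} and Lemma \ref{lem:gauge}(a), $p\,w(T_{n+1})\geq w(T_n)-2c$. Hence $w(T_n)\geq\min(w(T_0),-2c)$ for all $n$. So for large $c_2$ the functions
\[\mu_n(\varphi)=\min\big(0,w(\tr(\varphi T_n))\big)\]
take values in $I$. They define states. Condition \eqref{eq:edge} follows from \eqref{eq:cartier} and \eqref{eq:trace}; the truncation at $0$ is harmless because $\omega_\alpha\geq0$.
\end{proof}

Finally, we show that along standard links the states are periodic up to an automorphism of $k$.

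\begin{Lemma}\label{lem:period}
There are integers $m_0,h\geq1$ and an automorphism $\sigma$ of $k$ over $\F_q$ with the following property. If $z_0,\ldots,z_{m_0+h}$ is a path whose presentations and links are all standard, then $z_0=\sigma(z_h)$.
\end{Lemma}

\begin{proof}
Put $G_\alpha(\varphi)=C_\alpha(\Pi\varphi\Pi)$. For $s\in I$, let $\kappa_\alpha(s)$ be the least element of $\frac1b\Z$ which is $\geq(s-\omega_\alpha)/p$. It lies in $I$, as $0\leq\omega_\alpha\leq c_2$. For a standard edge, \eqref{eq:edge} says that $\mu(\varphi)\geq s$ if and only if $\mu^+(G_\alpha\varphi)\geq\kappa_\alpha(s)$ for all $\alpha$.

The operator $G_\alpha$ is $p^{-1}$-linear and preserves the finite set $W(\F_q)$. So $(G_\alpha,\kappa_\alpha)$ defines an element of the finite monoid of pairs of self-maps of $W(\F_q)$ and of $I$. Let $\Omega_m$ be the set of products of exactly $m$ of these elements. Let $(\varphi_j)$ be an $\F_q$-basis of $W(\F_q)$. Along $m$ standard edges we then have, for $\lambda_j\in k$,
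\[\mu_i\Big(\sum_j\lambda_j\varphi_j\Big)\geq s\iff\mu_{i+m}\Big(\sum_j\lambda_j^{1/p^m}G\varphi_j\Big)\geq\kappa(s)\ \text{ for all }(G,\kappa)\in\Omega_m.\]
Since $\Omega_m$ determines $\Omega_{m+1}$, the sequence $(\Omega_m)$ is eventually periodic. Choose $m_0$ and $h$ such that $\Omega_{m_0}=\Omega_{m_0+h}$ for all gauges, and such that $p^h$ is a power of $q$. Put $\sigma(\lambda)=\lambda^{p^h}$. Comparing the cases $(i,m)=(0,m_0+h)$ and $(i,m)=(h,m_0)$ gives $\mu_0(\varphi)=\mu_h(\sigma^{-1}\varphi)$, as claimed.
\end{proof}

\section{Bounded Stratified Bundles with Arbitrary Monodromy}\label{sec:closing}

Case (i) of Theorem \ref{thm:main} follows from the next statement.

\begin{Lemma}[Main Lemma]\label{lem:main}
Let $X\subset\Xb$ and $\fg$ be defined over $\Fb$. If $X$ carries a nontrivial $\fg$-bounded stratified bundle of rank $r$, then it carries one of rank $r$ which has finite monodromy and is defined over $\Fb$.
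\end{Lemma}

\begin{proof}[Proof of Theorem \ref{thm:main} in case \textup{(i)}, assuming Lemma \ref{lem:main}]
Take for $\fg$ the gauges attached to $R$ by Proposition \ref{prop:log}, with coordinates defined over $\Fb$. Then (a) follows from the lemma and Corollary \ref{cor:reps}.

For (b), consider the connected Galois \'etale coverings of $X$ which are defined over $\Fb$ and have ramification bounded by $R$. Since $\pi_1(X,R)$ is finite, there is one of maximal degree, say $f:Y\to X$. Let $\overline{Y}$ be the normalization of $\Xb$ in $Y$. Its boundary divisors are the extensions $v'$ of the $v\in\Sigma_\infty$. By Lemma \ref{lem:fields}, each $(v',x_v,a_v)$ is a gauge on $k(Y)$, once $v'$ and $a_v$ are multiplied by the ramification index. If $E\in\Strat(X,R)$, then $f^*E$ is bounded for these gauges, because it has the same Taylor matrices as $E$.

Suppose that $f^*E$ is nontrivial. The Main Lemma gives a nontrivial bounded bundle on $Y$ with finite monodromy, defined over $\Fb$. Its minimal trivializing covering $Y'\to Y$ has degree $>1$ and is defined over $\Fb$. By \eqref{eq:fundamental}, every element of $k(Y')$ has a bounded Taylor series at every extension of every $v\in\Sigma_\infty$. This property passes to conjugate fields and to composita, hence to the Galois closure of $k(Y')/K$. By Lemma \ref{lem:fields}, this contradicts the maximality of $Y$. So $f^*E$ is trivial.
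\end{proof}

The proof of the Main Lemma requires two facts about correspondences. For $\Gamma\subset Z\times Z$, a \emph{path} is a sequence $(z_i)$ with $(z_i,z_{i+1})\in\Gamma$. We write $\Gamma^\ell$ for the set of pairs joined by a path of length $\ell$. It is constructible if $\Gamma$ is.

\begin{Lemma}\label{lem:recurrent}
Let $Z$ be a scheme of finite type over an algebraically closed field, and $\Gamma\subset Z\times Z$ a constructible subset. Suppose that $\Gamma$ has an infinite path over some algebraically closed extension field. Then there are an integer $\ell\geq1$, an irreducible closed subset $Z_1\subset Z$, and an irreducible locally closed subset $C\subset\Gamma^\ell\cap(Z_1\times Z_1)$ which dominates both factors.
\end{Lemma}

\begin{proof}
We use noetherian induction on $Z$. Let $s$ be the number of irreducible components of $Z$. The set of paths of length $s$ is a finite union of irreducible locally closed subsets of $Z^{s+1}$. Suppose that for one of these, each of the $s+1$ projections dominates a component of $Z$. Then two of the projections dominate the same component $Z_1$, and the image under this pair contains a suitable $C$.

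Otherwise there is a nowhere dense closed subset $Z'\subset Z$ which every path of length $s$ meets. The given infinite path then induces an infinite path for the restriction of $\Gamma\cup\dots\cup\Gamma^{s+1}$ to $Z'$. By induction we obtain $Z_1$ and a set $C$ contained in a finite union of sets $\Gamma^\ell$. A dense open subset of $C$ lies in one of them.
\end{proof}

\begin{Theorem}[{Hrushovski \cite{Hru}, see \cite[Thm.~0.1]{Var}}]\label{thm:hrushovski}
Let $Z$ and $C$ be irreducible schemes of finite type over $\Fb$, with $Z$ defined over $\F_q$, and let $\gamma_1,\gamma_2:C\to Z$ be dominant. For all large $n$ there is $u\in C(\Fb)$ with $\gamma_2(u)=\phi_{q^n}(\gamma_1(u))$, where $\phi_{q^n}$ is the Frobenius of $Z$ over $\F_{q^n}$.
\end{Theorem}

We may enlarge $q$ so that $C$, $\gamma_1$ and $\gamma_2$ are also defined over $\F_q$. The conjugates $u_i=\phi_{q^n}^i(u)$ then form a periodic sequence with
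\begin{equation}\label{eq:cycle}
\gamma_2(u_i)=\gamma_1(u_{i+1}).
\end{equation}
Together with Lemma \ref{lem:recurrent}, this shows that \emph{a constructible correspondence over $\Fb$ with an infinite path over $k$ has a closed path over $\Fb$.}

\begin{proof}[Proof of Lemma \ref{lem:main}]
Let $E$ be nontrivial and $\fg$-bounded. By Proposition \ref{prop:bounded}, it is defined by a chain as in Lemma \ref{lem:gaps}. By Proposition \ref{prop:states}(c), this chain underlies an infinite path of states $(z_n)$.

We first shorten the gaps between the non-split windows $[n_i,n_i+J]$. Suppose that a gap contains $m_0+h$ standard edges, beginning at $z_j$. By Lemma \ref{lem:period}, $z_j=\sigma(z_{j+h})$. We replace the tail of the path starting at $z_j$ by the image under $\sigma$ of the tail starting at $z_{j+h}$. By Proposition \ref{prop:states}(a), the result is again a path, and the later non-split windows remain non-split. Repeat this until the gap has fewer than $m_0+h$ standard edges, and then pass to the next gap. Each position is changed only finitely often. In the limit we obtain an infinite path, and an integer $M$, such that every segment of $M$ edges contains a non-split window.

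Now take as vertices the paths of length $M$ which contain a non-split window. Join two of them if the last $M-1$ edges of the first are the first $M-1$ edges of the second. By Proposition \ref{prop:states}(a), this is a constructible correspondence over $\Fb$, and we have just found an infinite path in it over $k$. So it has a closed path over $\Fb$. In other words, there is a periodic infinite path of states, defined over $\Fb$, which contains a non-split window.

Let $E'$ be the stratified bundle of rank $r$ defined by this path. It is $\fg$-bounded by Proposition \ref{prop:states}(b), and nontrivial by Lemma \ref{lem:windows}(b). If $m$ is the period, its stratification is induced by an isomorphism $F^{m*}E'\cong E'$. By \cite[Prop.~4.1.1]{Kat2}, such a bundle acquires a basis fixed by this isomorphism on a finite \'etale covering. Fixed sections lie in every $E_n'$, so they are horizontal. Hence $E'$ has finite monodromy.
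\end{proof}

\section{Boundaries of Codimension at Least Two}\label{sec:small}

Now $k$ is arbitrary and $\Sigma_\infty=\emptyset$. We find a closed path in a special fiber and then lift it to the generic fiber.

\begin{proof}[Proof of Theorem \ref{thm:main} in case \textup{(ii)}]
Hypothesis (ii) passes to the normalization of $\Xb$ in a finite \'etale covering of $X$. So (b) follows by applying (a) to the universal covering, and it remains to prove (a).

Let $E$ be nontrivial of rank $r$. The $H^0(X,E_n)$ form a decreasing sequence of subspaces of the finite dimensional space $H^0(X,E)$. Their intersection is the space of horizontal sections. After discarding finitely many terms, we may thus assume that $h^0(X,E_n)<r$ for all $n$.

\emph{Step 1: A family.} A presentation now defines a reflexive sheaf on $\Xb$, and the presentations of bounded degree are parametrized by a constructible set. We spread out this sheaf from geometric generic points, and use generic flatness and noetherian induction. By Proposition \ref{prop:bounded}, we get a $k$-scheme $Z$ of finite type and a $Z$-flat coherent sheaf $\cE$ on $\Xb\times Z$ whose fibers are reflexive and include the extensions of all the $E_n$. We may assume that all fibers are locally free on $X$ and have $h^0<r$. In the same way we arrange that $F^*(\cE|_{X\times Z})$ extends to a flat family with reflexive fibers.

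The $\Isom$-functor of two flat families of coherent sheaves on a proper scheme is represented by a scheme of finite type \cite[Tag 08K9]{Stacks}. So the condition $\cE_z|_X\cong F^*(\cE_{z'}|_X)$ defines a constructible correspondence on $Z$, and it has an infinite path. Apply Lemma \ref{lem:recurrent}. Replace $Z$ by the reduced scheme $Z_1$, and $C$ by a suitable variety dominating it. We obtain dominant maps $\gamma_1,\gamma_2:C\to Z$ of integral schemes, with $\gamma_2$ flat, and an isomorphism
\begin{equation}\label{eq:family}
\gamma_1^*\cE\cong F^{\ell*}\gamma_2^*\cE\quad\text{on }X\times C.
\end{equation}

\emph{Step 2: A closed path in a special fiber.} Spread out these data over an integral affine $\Fb$-scheme $S$ of finite type, with $\cO(S)\subset k$, keeping the notation. After shrinking $S$, we may assume the following. All schemes are flat over $S$. The fibers of $\Xb$ are normal, with boundary of codimension $\geq2$. The sheaf $\cE$ is $Z$-flat with reflexive fibers. The map $\gamma_2$ is flat. Over closed points of $S$, the $\gamma_i$ are dominant maps of irreducible schemes.

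In a closed fiber, Theorem \ref{thm:hrushovski} gives a periodic sequence as in \eqref{eq:cycle}, say of period $m$. Let $C^{(j)}=C\times_{\gamma_2,Z,\gamma_1}\dots\times_{\gamma_2,Z,\gamma_1}C$ be the $j$-fold product. Replace $C$ by $C^{(m)}$, with its two outer maps to $Z$, and replace $\ell$ by $\ell m$. Then $\gamma_2$ is still flat, \eqref{eq:family} still holds, and there is a closed point $u\in C$ with $\gamma_1(u)=\gamma_2(u)$.

\emph{Step 3: Lifting.} Let $\mathcal{I}\to C$ be the scheme of isomorphisms $\gamma_1^*\cE\cong\gamma_2^*\cE$ of sheaves on $\Xb$. We claim that $\mathcal{I}$ dominates $S$.

Let $\cO_j$ be the local ring of $C^{(j)}$ at $(u,\ldots,u)$. Since $\gamma_2$ is flat, the projection to the last factor makes $\cO_j$ faithfully flat over $\cO_1$. Number the vertices of the tautological path from its end as $z_0,\ldots,z_j\in Z(\cO_j)$. By \eqref{eq:family}, $\cE_{z_{i+1}}\cong F^{\ell*}\cE_{z_i}$ on $X_{\cO_j}$. The points $z_0$ and $z_1$ are defined over $\cO_1$, and they agree modulo its maximal ideal $\mathfrak{m}$.

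Let $\mathfrak{m}_j\subset\cO_1$ be the ideal generated by the $p^{\ell(j-1)}$-th powers of the elements of $\mathfrak{m}$. Over $\cO_1/\mathfrak{m}_j$, the morphism $F^{\ell(j-1)}$ factors through the closed fiber. Hence
\[\cE_{z_j}\cong F^{\ell(j-1)*}\cE_{z_1}\cong F^{\ell(j-1)*}\cE_{z_0}\cong\cE_{z_{j-1}}\quad\text{on }X_{\cO_j/\mathfrak{m}_j\cO_j}.\]
The sheaves $\cE_{z_j}$ and $\cE_{z_{j-1}}$ are flat with reflexive fibers, so they have depth $\geq2$ along the boundary. Therefore this isomorphism extends to $\Xb$ \cite[6.3.1, 5.10.5]{EGA}. Thus $\mathcal{I}$ has a point with values in the $\cO(S)$-algebra $\cO_j/\mathfrak{m}_j\cO_j$, for every $j$.

If $\mathcal{I}$ did not dominate $S$, some nonzero $g\in\cO(S)$ would pull back to zero on $\mathcal{I}$. Its image in $\cO_1$ would lie in $\mathfrak{m}_j\cO_j\cap\cO_1=\mathfrak{m}_j$ for all $j$, and so would vanish by Krull's intersection theorem. This is impossible, since $\cO_1$ is flat over the domain $\cO(S)$. The claim follows.

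Consequently $\mathcal{I}$ has a $k$-point above $\Spec k\to S$. By \eqref{eq:family}, this point gives a vector bundle $E'$ of rank $r$ on the original variety $X$, with $F^{\ell*}E'\cong E'$ and $h^0(X,E')<r$. As at the end of Section \ref{sec:closing}, $E'$ is a stratified bundle with finite monodromy. It is nontrivial, so Corollary \ref{cor:reps} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} A.~Abbes and T.~Saito, \emph{Ramification of local fields with imperfect residue fields}, Amer. J. Math. \textbf{124} (2002).

\bibitem{And} G.~W. Anderson, \emph{An elementary approach to $L$-functions mod $p$}, J. Number Theory \textbf{80} (2000).

\bibitem{Chr} G.~Christol, \emph{Ensembles presque p\'eriodiques $k$-reconnaissables}, Theoret. Comput. Sci. \textbf{9} (1979).

\bibitem{EM} H.~Esnault and V.~Mehta, \emph{Simply connected projective manifolds in characteristic $p>0$ have no nontrivial stratified bundles}, Invent. Math. \textbf{181} (2010).

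\bibitem{ES} H.~Esnault and V.~Srinivas, \emph{Simply connected varieties in characteristic $p>0$}, with an appendix by J.-B.~Bost, Compos. Math. \textbf{152} (2016).

\bibitem{Gie} D.~Gieseker, \emph{Flat vector bundles and the fundamental group in non-zero characteristics}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{2} (1975).

\bibitem{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, seconde partie}, Publ. Math. IH\'ES \textbf{24} (1965).

\bibitem{Gro} A.~Grothendieck, \emph{Repr\'esentations lin\'eaires et compactification profinie des groupes discrets}, Manuscripta Math. \textbf{2} (1970).

\bibitem{Hru} E.~Hrushovski, \emph{The elementary theory of the Frobenius automorphisms}, arXiv:math/0406514.

\bibitem{Kat1} N.~M. Katz, \emph{Nilpotent connections and the monodromy theorem: applications of a result of Turrittin}, Publ. Math. IH\'ES \textbf{39} (1970).

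\bibitem{Kat2} N.~M. Katz, \emph{$p$-adic properties of modular schemes and modular forms}, Lecture Notes in Math. \textbf{350}, Springer, 1973.

\bibitem{Ked} K.~S. Kedlaya, \emph{Swan conductors for $p$-adic differential modules, I: A local construction}, Algebra Number Theory \textbf{1} (2007).

\bibitem{Kin} L.~Kindler, \emph{Regular singular stratified bundles and tame ramification}, arXiv:1210.5077.

\bibitem{Kin2} L.~Kindler, \emph{Evidence for a generalization of Gieseker's conjecture on stratified bundles in positive characteristic}, arXiv:1210.7634.

\bibitem{LZ} A.~Langer and L.~Zhang, \emph{$F$-divided bundles on normal $F$-finite schemes}, arXiv:2510.10582.

\bibitem{Sai} T.~Saito, \emph{Wild ramification and the characteristic cycle of an $\ell$-adic sheaf}, J. Inst. Math. Jussieu \textbf{8} (2009).

\bibitem{Stacks} The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem{Var} Y.~Varshavsky, \emph{Intersection of a correspondence with a graph of Frobenius}, arXiv:1405.6381.

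\bibitem{Xia} L.~Xiao, \emph{On ramification filtrations and $p$-adic differential modules, I: equal characteristic case}, Algebra Number Theory \textbf{4} (2010).

\end{thebibliography}
\end{document}
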